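\documentclass[11pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}^1}
\newcommand{\PSL}{{\rm PSL}}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}

\title{Kleinian models for hyperconvex groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study discrete subgroups of $\PSL(d,\C)$ whose limit set is connected and uniformly hyperconvex, without assuming that they are Anosov or finitely generated. We prove that every such group is quasi-conformally conjugate, on its limit set, to a Kleinian group. We deduce finiteness theorems, an ending lamination theorem and a double limit theorem for these groups, and we show that the doubly degenerate ones all come from $\PSL(2,\C)$.
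\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The theory of Kleinian surface groups has two halves. The first is about quasi-Fuchsian groups, which Bers parametrized by pairs of Riemann surfaces. The second is about their limits. Thurston's Double Limit Theorem produces groups in which one or both Riemann surfaces have been replaced by a lamination, and the Tameness and Ending Lamination Theorems classify the groups that arise.

Farre, Pozzetti and Viaggi \cite{FPV2} carried much of the first half to $\PSL(d,\C)$, as part of a program proposed by Wienhard \cite{Wie}. They attach to a hyperconvex representation of a surface group laminated Ahlfors--Bers parameters, and show that in the fully hyperconvex case these determine it. In \cite{FPV1} they prove that a hyperbolic group with a hyperconvex representation is virtually isomorphic to a convex cocompact Kleinian group. Both papers concern Anosov representations, and \cite{FPV1} asks what survives without this assumption. Degenerations of Anosov representations are understood only in special families, and they can be quite unlike Kleinian ones; see Bobb--Farre \cite{BF}, and Canary's survey \cite{Can25} for context.

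The goal of this paper is to develop the second half of the theory for hyperconvex groups.

Let $\F$ be the manifold of full flags $z=(z^1\subset\dots\subset z^{d-1})$ in $\C^d$. If $\Lambda\subset\F$ consists of pairwise transverse flags, each $z\in\Lambda$ defines \emph{tangent projections}
\[
\xi^k_z:\Lambda\to\mathbb P(z^{k+1}/z^{k-1})\cong\CP,\qquad
\xi^k_z(x)=[x^{d-k}\cap z^{k+1}],\quad \xi^k_z(z)=[z^k],
\]
for $1\le k\le d-1$. The set $\Lambda$ is \emph{hyperconvex} if they are all injective. We call it \emph{uniformly hyperconvex} if, moreover, its triples stay in a compact set of hyperconvex triples modulo $\PSL(d,\C)$, and the $d-1$ projections from any one point are uniformly quasi-symmetric to each other (Definition \ref{d.uniform}). For $d=3$ and $\Lambda$ connected, this just says that the triple ratios of $\Lambda$ lie in a compact subset of $\C-\{0,-1\}$ (Proposition \ref{p.triples}).

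A \emph{uniformly hyperconvex group} is a discrete subgroup $\Gamma<\PSL(d,\C)$ acting minimally on a uniformly hyperconvex continuum $\Lambda$, its \emph{limit set}. Continua are assumed to have more than one point. Every fully hyperconvex Anosov group with connected boundary is an example. So is the image, under the irreducible representation $\iota:\PSL(2,\C)\to\PSL(d,\C)$, of any Kleinian group whose limit set is a continuum. Unlike the Anosov condition, uniform hyperconvexity with fixed constants passes to limits.

Our main result is the following.

\begin{thmA}\label{A}
Let $\Gamma<\PSL(d,\C)$ be a uniformly hyperconvex group with limit set $\Lambda$. For every $z\in\Lambda$ and every $k$ there are a discrete faithful representation $\sigma:\Gamma\to\PSL(2,\C)$ and a $K$-quasi-conformal homeomorphism $h$ of $\CP$ such that $h\circ\xi^k_z$ is a $\sigma$-equivariant homeomorphism from $\Lambda$ onto the limit set of $\sigma(\Gamma)$. The constant $K$ depends only on the constants of uniform hyperconvexity.
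\end{thmA}

We call $\sigma$ a \emph{Kleinian model} of $\Gamma$. It brings the structure theory of hyperbolic $3$-manifolds to bear on $\Gamma$. We say that $\Gamma$ is \emph{geometrically finite} if every point of $\Lambda$ is conical or bounded parabolic.

\begin{thmA}\label{B}
Let $\Gamma$ be a finitely generated uniformly hyperconvex group.
\begin{enumerate}
\item $\Gamma$ is finitely presented and $\Lambda$ is locally connected.
\item Either $\Lambda$ is a Veronese curve and $\Gamma$ is conjugate into $\iota(\PSL(2,\C))$, or every $\xi^k_z(\Lambda)$ has zero area. In the second case the components of $\CP-\xi^k_z(\Lambda)$ fall into finitely many $\Gamma$-orbits, and their stabilizers are isomorphic to Fuchsian lattices.
\item If $\Gamma$ is not geometrically finite, then $\Lambda$ has Hausdorff dimension $2$.
\end{enumerate}
\end{thmA}

For a closed oriented surface $S$ of genus at least two we obtain a classification. An element is \emph{parabolic} if it has infinite order and exactly one fixed point in $\Lambda$.

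\begin{thmA}\label{C}
Let $\rho:\pi_1(S)\to\PSL(d,\C)$ be an isomorphism onto a uniformly hyperconvex group without parabolic elements. There is a continuous equivariant surjection $\partial\pi_1(S)\to\Lambda$, and exactly one of the following holds.
\begin{enumerate}
\item It is a homeomorphism, and $\rho$ is a fully hyperconvex Anosov representation.
\item It collapses one filling lamination $\lambda$. Then $\rho$ is determined up to conjugacy by $\lambda$ and by its Ahlfors--Bers parameters $E^1_\rho,\dots,E^{d-1}_\rho$.
\item It collapses two filling laminations. Then $\rho$ is conjugate to $\iota\circ\sigma$, where $\sigma$ is a doubly degenerate Kleinian surface group with these ending laminations.
\end{enumerate}
\end{thmA}

The parameter $E^k_\rho$ is the marked disk $\CP-\xi^k_z(\Lambda)$; see \S\ref{s.surface}. It plays the role of one leaf of the laminated parameter of \cite{FPV2}. So (2) extends the injectivity of their Ahlfors--Bers map to singly degenerate groups, while (3) says that there are no new doubly degenerate groups.

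Lastly, convergence is governed by the models.

\begin{thmA}\label{D}
Let $\Gamma$ be finitely generated and let $\rho_n:\Gamma\to\PSL(d,\C)$ be isomorphisms onto uniformly hyperconvex groups, with constants independent of $n$. Suppose that their Kleinian models $\sigma_n$ converge to $\sigma$. Then, up to conjugation and subsequences, $\rho_n$ converges to a discrete faithful representation $\rho$. If the limit set of $\sigma$ is $\CP$, then $\rho$ is conjugate to $\iota\circ\sigma$.
\end{thmA}

By Thurston's theorems \cite{Th1,Th2}, a subsequence of the models converges up to conjugation in two important cases. The first is when $\Gamma$ is the fundamental group of a compact acylindrical hyperbolizable $3$-manifold. The second is when $\Gamma=\pi_1(S)$ and the models are quasi-Fuchsian, with Bers parameters converging to two laminations that together fill $S$. These parameters are at bounded distance from the leaves of the laminated parameters of $\rho_n$, so in the second case Theorem \ref{D} is a double limit theorem for hyperconvex representations.

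Let us describe the proof of Theorem \ref{A}. An element $\gamma$ does not act on $\xi^k_z(\Lambda)$ by a M\"obius map, because it moves the center of projection. Everything therefore rests on comparing different centers.

\begin{thmA}\label{E}
Let $\Lambda$ be a uniformly hyperconvex continuum. For all $z,w\in\Lambda$ and all $k$, the map $\xi^k_w\circ(\xi^k_z)^{-1}$ extends to a $K$-quasi-conformal homeomorphism $\CP\to\CP$, with $K$ depending only on the constants of uniform hyperconvexity.
\end{thmA}

It is not enough to show that this map is quasi-M\"obius, since such a map can permute long thin strands of a continuum. We use two further facts. The first is analytic. On the cylinder obtained by removing the images of $z$ and $w$, the map is uniformly complex differentiable, so it extends to a neighborhood of definite size. The second is topological. Sliding the center from $z$ to $w$ inside the connected set $\Lambda$ shows that the cyclic order of strands is preserved. A compactness argument then lets us fill in the holes of the neighborhood with bounded distortion.

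We pass from Theorem \ref{E} to Theorem \ref{A} with theorems of Markovic and Sullivan. This step follows the treatment of Sierpi\'nski carpets in \cite{FPV1}. There the peripheral circles are used to extend the action, and other hyperbolic groups are handled, up to virtual isomorphism, by a theorem of Ha\"issinsky. Theorem \ref{E} applies to an arbitrary continuum, and this is what gives access to degenerate groups. The differentiability of hyperconvex limit sets goes back to Pozzetti--Sambarino--Wienhard \cite{PSW}. The rigidity of spherical limit sets (Proposition \ref{p.sphere}) has predecessors in Buchanan's theorem on complex ovals \cite{Buc} and, for Anosov groups, in work of Canary--Zhang--Zimmer \cite{CZZ}.

We stress that the question of \cite{FPV1} is answered only under the uniformity hypothesis. We do not know whether Theorem \ref{A} holds for every finitely generated group with a merely hyperconvex limit set. We also work with full flags throughout, and we do not determine which parameters occur in Theorem \ref{C}(2).

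\section{Uniformly hyperconvex sets}

In this section we write hyperconvexity in coordinates, define its uniform version, and prove that it passes to limits. We set $G=\PSL(d,\C)$, and denote by $T$, $U$, $U^-$ the diagonal, upper unitriangular and lower unitriangular subgroups.

\subsection{Shapes of triples}

A \emph{chart at} $z\in\F$ is a basis with $z^j=\langle e_1,\dots,e_j\rangle$. Its \emph{origin} is the opposite flag $z^-$. Every flag $x$ transverse to $z$ is $u_xz^-$ for a unique $u_x\in U$. Let $p_k:U\to\C$ be the homomorphism $u\mapsto u_{k,k+1}$, and set
\[
p_k(x)=p_k(u_x),\qquad v(x,y)=u_x^{-1}u_y,\qquad d_k(x,y)=|p_k(x)-p_k(y)|.
\]
The line $x^{d-k}\cap z^{k+1}$ is spanned by $u_xe_{k+1}$. Hence $\xi^k_z(x)=p_k(x)$ in an affine coordinate with $\xi_z^k(z)=\infty$. A change of chart changes $p_k$ by an affine map and conjugates $v(x,y)$ by an element of $T$.

\begin{dfn}[Shape]
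A triple $(z,x,y)$ of pairwise transverse flags is \emph{hyperconvex} if $d_k(x,y)\ne0$ for all $k$, and the same holds for every reordering of the triple. In this case $v(x,y)=tv_0t^{-1}$ for a unique $t\in T$ and a unique $v_0\in U$ with $p_k(v_0)=1$ for all $k$. We call $v_0$ the \emph{shape} of the triple, and write $\mathcal S$ for the space of shapes.
\end{dfn}

Two hyperconvex triples with the same shape differ by a unique element of $G$, which depends continuously on them.

\begin{dfn}[Uniform hyperconvexity]\label{d.uniform}
Let $\K\subset\mathcal S$ be compact and let $\eta$ be a homeomorphism of $[0,\infty)$. A compact set $\Lambda\subset\F$ is \emph{$(\K,\eta)$-hyperconvex} if:
\begin{enumerate}
\item[(H1)] every ordered triple of distinct points of $\Lambda$ is hyperconvex, with shape in $\K$;
\item[(H2)] for every $z\in\Lambda$, all $k,l$, and all $x,y,y'\in\Lambda-\{z\}$ with $x\neq y'$, in a chart at $z$,
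\[
\frac{d_l(x,y)}{d_l(x,y')}\le\eta\left(\frac{d_k(x,y)}{d_k(x,y')}\right).
\]
\end{enumerate}
It is \emph{uniformly hyperconvex} if this holds for some $(\K,\eta)$.
\end{dfn}

From now on, a constant is \emph{uniform} if it depends only on $d$, $\K$ and $\eta$. By (H1), the entries of $v(x,y)$ satisfy
\begin{equation}\label{e.entries}
|v(x,y)_{ab}|\le C\prod_{a\le m<b}d_m(x,y)\qquad(a<b)
\end{equation}
with $C$ uniform.

The \emph{Veronese curve} is the closed orbit of $\iota(\PSL(2,\C))$ in $\F$. In a suitable chart it is $\zeta\mapsto\exp(\zeta N)z^-$, where $N$ has ones on the superdiagonal and zeros elsewhere. It has the single shape $\exp N$, and satisfies (H2) with $\eta={\rm id}$.

The limit set of a fully hyperconvex Anosov group is also uniformly hyperconvex. Indeed, (H1) follows from the cocompactness of the action on triples. The two ratios in (H2) are invariant functions of $(z,x,y',y)$ with values in $[0,\infty]$. They are continuous by \cite[Lemma 2.8]{FPV1}, vanish exactly when $y=x$, and are infinite exactly when $y=z$. So (H2) follows from cocompactness as well.

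For connected sets, the second condition often comes for free.

\begin{prop}\label{p.triples}
Suppose that no $(k,k+2)$ entry vanishes on $\K$; this is automatic if $d=3$. Then there is $\eta$ such that every continuum satisfying {\rm (H1)} satisfies {\rm (H2)}.
\end{prop}

\begin{proof}
It suffices to treat adjacent indices $k,l$. We first claim that for some $\epsilon\in(0,1)$, depending only on $\K$, there are no distinct $x,y,y'$ with
\begin{equation}\label{e.cherry}
d_k(x,y)\le\epsilon\, d_k(x,y')\quad\text{and}\quad d_l(x,y')\le\epsilon\, d_l(x,y).
\end{equation}
By symmetry let $l=k+1$, and rescale by $T$ so that $d_k(x,y')=d_l(x,y)=1$. Consider the diagonal $3\times3$ blocks with indices $k,k+1,k+2$. As $\epsilon\to0$, by \eqref{e.entries}, the blocks of $v(x,y)$ and $v(x,y')$ approach elementary matrices supported at $(k+1,k+2)$ and at $(k,k+1)$. In $v(y,y')=v(x,y)^{-1}v(x,y')$ the entries $p_k,p_{k+1}$ then have modulus tending to $1$, and the $(k,k+2)$ entry tends to $0$. This contradicts the assumption on $\K$.

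Next, every $p_k$ is continuous at $z$. If $y_n\to z$, then along a subsequence some $p_k(y_n)$ tends to $\infty$, by \eqref{e.entries}. Suppose that $p_l(y_n)$ converged along a further subsequence for an adjacent $l$. Fix $x$ with $p_l(x)$ different from the limit. For $m\gg n\gg1$, the points $y_n,x,y_m$ would satisfy \eqref{e.cherry}. So all the $p_l(y_n)$ tend to $\infty$. Since $\Lambda$ is connected, $d_l(x,\cdot)$ therefore takes every positive value.

It remains to show that for every $\theta$ there is $M$ such that
\[
d_l(x,y)\ge M\,d_l(x,y')\quad\Longrightarrow\quad d_k(x,y)\ge\theta\, d_k(x,y').
\]
This implication, for both orders of $k$ and $l$, gives (H2). Suppose that the first inequality holds and the second fails. Choose $y_1,\dots,y_n$ with $d_l(x,y_i)=(4/\epsilon)^id_l(x,y')\le\epsilon\, d_l(x,y)$; here $n\to\infty$ as $M\to\infty$. By the claim, $d_k(x,y_i)\le\theta\epsilon^{-1}d_k(x,y')$. For $n$ large, two of these points, $y_i$ and $y_j$ with $i<j$, satisfy $d_k(y_i,y_j)\le\frac\epsilon2d_k(x,y')$. Pick $x'\in\{x,y'\}$ with $d_k(y_i,x')\ge\frac12d_k(x,y')$. Since $d_l(y_i,x')\le2d_l(x,y_i)\le\epsilon\, d_l(y_i,y_j)$, the points $y_i,y_j,x'$ satisfy \eqref{e.cherry}, a contradiction.
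\end{proof}

\subsection{Compactness}

\begin{lem}\label{l.compact}
Let $\Lambda_n$ be $(\K,\eta)$-hyperconvex continua converging to $\Lambda$ in the Hausdorff topology. Suppose that they contain triples converging to a triple of pairwise transverse flags. Then $\Lambda$ is a $(\K,\eta)$-hyperconvex continuum. If $z_n,x_n\in\Lambda_n$ converge to $z,x$, then $\xi^k_{z_n}(x_n)\to\xi^k_z(x)$.
\end{lem}

\begin{proof}
Call the triples $(c_n,a_n,b_n)\to(c,a,b)$. After applying elements of $G$ that tend to the identity, we may assume $c_n=c$ and $a_n=a$. Work in a chart at $c$ with origin $a$. We have $p_k(b)\ne0$ for all $k$, for otherwise \eqref{e.entries} would make $u_b$ block diagonal, and $b$ would not be transverse to $a$.

Let $x_n\in\Lambda_n-\{c\}$. By (H2), along a subsequence, either all the $p_k(x_n)$ are bounded or they all tend to $\infty$. In the first case $u_{x_n}$ is bounded, by \eqref{e.entries}. In the second case $x_n=t_nv_na$ with $v_n\in\K$, where $t_n\in T$ expands all the coordinates $p_k$ by factors tending to $\infty$. The flags $v_na$ lie in a compact set of flags transverse to $a$, so $x_n\to c$.

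Thus all points of $\Lambda-\{c\}$ are transverse to $c$. Let $x,y$ be two of them. Apply (H2) to approximating points, taking $y'$ to be $a_n$ or $b_n$. It shows that the numbers $d_k(x,y)$ are all zero or all nonzero. If they are zero, then $x=y$ by \eqref{e.entries}. If not, then $v(x,y)$ is $T$-conjugate to an element of $\K$, so $x$ and $y$ are transverse.

Distinct points of $\Lambda$ are therefore transverse, and we can repeat the argument with any point $z\in\Lambda$ in the place of $c$. This gives (H1) and (H2) for $\Lambda$. The convergence of the projections is clear if $x\ne z$. If $x=z$, then $u_{x_n}$ is unbounded, so $p_k(x_n)\to\infty$ by the dichotomy above.
\end{proof}

In particular, for a single uniformly hyperconvex continuum, $\xi^k_z(x)$ is continuous in $(z,x)$, and each $\xi^k_z$ is an embedding.

\section{Changing the center of projection, proof of Theorem \ref{E}}

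Fix a $(\K,\eta)$-hyperconvex continuum $\Lambda$, an index $k$, and points $z\neq w$ of $\Lambda$. Let $f,g:\Lambda\to\CP$ be the projections $\xi^k_z$ and $\xi^k_w$, in coordinates such that both send $w$ to $0$ and $z$ to $\infty$. We identify $\C^*$ with the flat cylinder $A=\C/2\pi i\mathbb Z$ through the logarithm. Distances and derivatives refer to $A$, whose ends we still call $0$ and $\infty$. Set
\[
X=f(\Lambda-\{z,w\})\subset A,\qquad\varphi=g\circ f^{-1}:X\to A.
\]
Since $X\cup\{0,\infty\}$ is connected, $X$ meets every circle $\{{\rm Re}=\text{const}\}$.

\subsection{Uniform differentiability}

\begin{prop}\label{p.diff}
There are a uniform constant $L$ and a uniform function $\omega$, with $\omega(r)\to0$ as $r\to0$, such that $\varphi$ is $L$-bi-Lipschitz and the following holds. For every $x\in X$ there is $c(x)\in\C$ with $L^{-1}\le|c(x)|\le L$ and
\[
|\varphi(y)-\varphi(y')-c(x)(y-y')|\le\omega(r)|y-y'|
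\]
for all $r\le L^{-1}$ and all $y,y'\in X$ within distance $r$ of $x$.
\end{prop}

\begin{proof}
In this proof $x,y,y'$ denote points of $\Lambda-\{z,w\}$. Work in a chart at $z$ with origin $w$, and let $w_0$ be the antidiagonal permutation matrix. As $x$ is transverse to $w$, there is a Gauss decomposition
\[
u_xw_0=u_x^-t_xn_x\in U^-TU,\qquad\text{and}\qquad x=u^-_xz.
\]
Let $q:U^-\to\C$ be the entry $(d-k+1,d-k)$, and put $q(x)=q(u_x^-)$. Reversing the basis gives a chart at $w$, in which $q(x)$ is the $k$-th tangent projection. So we may take $f=p_k$ and $g=1/q$.

Fix $x$ and act by $T$ so that $p_l(x)=1$ for all $l$. This only composes $\varphi$ with translations of $A$. Now $u_x\in\K$, so $u_x^-$, $t_x$, $n_x$ lie in fixed compact sets, and $q(x)$ lies in a fixed compact subset of $\C^*$.

Suppose that $d_k(x,y),d_k(x,y')\le r$. By (H2), $d_l(x,y),d_l(x,y')\le\eta(r)$ for every $l$. Hence $u_y$ and $u_{y'}$ are $O(\eta(r))$-close to $u_x$. Let $v=v(y,y')$ and $\bar v=w_0vw_0\in U^-$, so that $q(\bar v)=p_k(v)$. We have $y'=u_y^-t_yn_y\bar v\,z$, and therefore
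\[
(u_y^-)^{-1}u^-_{y'}=t_y\,[n_y\bar v]\,t_y^{-1},
\]
where $[\,\cdot\,]$ is the $U^-$ factor of the Gauss decomposition.

Write $\bar v=s\bar v_0s^{-1}$ with $s\in T$ and $v_0\in\K$. Conjugation by $s$ multiplies the subdiagonal entries by the numbers $p_l(v)=O(\eta(r))$. Conjugation by $s^{-1}$ multiplies the superdiagonal entries by the same numbers, so $s^{-1}n_ys=1+O(\eta(r))$. From $[n_y\bar v]=s\,[(s^{-1}n_ys)\bar v_0]\,s^{-1}$ we obtain
\[
q(y')-q(y)=\chi(t_x)\,\bigl(p_k(y')-p_k(y)\bigr)\bigl(1+O(\eta(r))\bigr),
\]
where $\chi$ is the character by which $T$ acts on $q$. In logarithmic coordinates this is the required estimate, with $c=-\chi(t_x)/q(x)$.

It shows that $\varphi$ is Lipschitz at small scales. If instead $e^{-1}\le|p_k(y)|\le e$, then (H2) bounds every $|p_l(y)|$ above and below. So $u_y$ lies in a fixed compact set on which $q$ is finite and nonzero, and $g(y)$ is at bounded distance from $g(x)$. As $X$ meets every circle $\{{\rm Re}=\text{const}\}$, it follows that $\varphi$ is Lipschitz at all scales. Exchanging $z$ and $w$ gives the same bound for $\varphi^{-1}$.
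\end{proof}

\subsection{Thickening}

Proposition \ref{p.diff} says that $(\varphi,c)$ is a $C^1$ Whitney jet with uniform modulus. Whitney's extension operator \cite[Chapter VI]{Ste} is local, so it applies to maps into $A$. It gives a $C^1$ extension $\Phi$ of $\varphi$ to a uniform neighborhood of $X$, such that $D\Phi$ is uniformly close to multiplication by $c(x)$ near each $x\in X$. So $\Phi$ is bi-Lipschitz and orientation preserving on balls of a uniform radius centered on $X$. Since $\varphi$ is globally bi-Lipschitz, there is a uniform $\delta>0$ such that $\Phi$ is a uniformly bi-Lipschitz embedding of the $5\delta$-neighborhood of $X$.

Tile $A$ by regular hexagons of a fixed diameter between $\delta/2$ and $\delta$. Let $\N$ be the union of the closed tiles at distance at most $\delta$ from $X$. It is a surface with polygonal boundary. We will only use the following properties, which pass to limits.

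\begin{dfn}[Thickening]
A \emph{thickening} of $\varphi$ is a pair $(\N,\Phi)$ such that:
\begin{itemize}
\item $\N$ is a union of tiles of a translate of this tiling, it contains the $\delta/2$-neighborhood of $X$, and each of its points is joined to $X$ by a path in $\N$ of length at most $2\delta$;
\item $\Phi$ is an orientation preserving, uniformly bi-Lipschitz embedding of the $5\delta$-neighborhood of $X$ that extends $\varphi$.
\end{itemize}
The \emph{holes} of $\N$ and of $\Phi(\N)$ are their complementary components in $A$.
\end{dfn}

The sets $\N\cup\{0,\infty\}$ and $\Phi(\N)\cup\{0,\infty\}$ are continua, so all holes are open disks. Each circle $\{{\rm Re}=\text{const}\}$ meets a bounded number of tiles. Hence $\N$ has finitely many ends. Those that converge to $0$ are cyclically ordered, and so are those that converge to $\infty$.

The next lemma is where we move the center of projection. Its proof uses the classical winding number invariant of a planar triod.

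\begin{lem}\label{l.order}
$\Phi$ preserves the cyclic order of the ends at $0$, and of the ends at $\infty$.
\end{lem}

\begin{proof}
By symmetry we consider three ends at $0$, and we use the coordinate $\zeta\in\C$. Choose pairwise disjoint connected neighborhoods $S_1,S_2,S_3\subset\N$ of these ends. Let $S_i'\subset S_i$ be the component of $\N\cap\{|\zeta|\le r\}$ that contains the $i$-th end. Take $r$ so small that every $S_j$ leaves the disk $\{|\zeta|\le r\}$, and every $\Phi(S_j)$ leaves a round disk containing the three sets $\Phi(S_i')$. Then, for $j\ne i$:
\begin{itemize}
\item[($*$)] each point of $S_j'$ can be joined to $\infty$ in the complement of $S_i'\cup\{0\}$, and the same holds for $\Phi(S_j')$ and $\Phi(S_i')$.
\end{itemize}

There is a continuum $Y_i\subset f(\Lambda)\cap\{|\zeta|\le r/2\}$ with $0\in Y_i\subset S_i'\cup\{0\}$. Indeed, take points $x_n\in X\cap S_i'$ tending to $0$. Let $C_n$ be the closure of the component of $x_n$ in $f(\Lambda)\cap\{0<|\zeta|<r/2\}$. Since $f(\Lambda)$ is a continuum, $C_n$ contains $0$ or meets the circle $|\zeta|=r/2$. If some $C_n$ contains $0$, we take it as $Y_i$. Otherwise we take a Hausdorff limit of the $C_n$. We regard $Y_i$ as a subset of $\Lambda$ containing $w$, and we choose $y_i\in Y_i-\{w\}$.

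For $z'\in\Lambda$, let $F_{z'}$ be $\xi^k_{z'}$ normalized to send $w$, $z$ and a fixed third point to $0$, $\infty$ and $1$. By Lemma \ref{l.compact}, $F_{z'}(x)$ is continuous in $(z',x)$. Up to scaling, $F_z=f$ and $F_w=g$. Choose a finite chain of points in $Y_i$ from $w$ to $y_i$, and let $\alpha_i(z')$ be the polygonal path through its image under $F_{z'}$. By compactness, if the chains are fine enough, then $\alpha_i(z')$ avoids $F_{z'}(y_j)$ for all $z'$ and all $j\ne i$.

Let $\theta_{ij}(z')$ be the variation of $\arg(\zeta-F_{z'}(y_j))$ along $\alpha_i(z')$, and set
\[
W(z')=\theta_{12}-\theta_{21}+\theta_{23}-\theta_{32}+\theta_{31}-\theta_{13}.
\]
Modulo $2\pi$ we have $\theta_{ij}-\theta_{ji}\equiv\pi+\arg F_{z'}(y_i)-\arg F_{z'}(y_j)$. So $W$ is an odd multiple of $\pi$. It is continuous and $\Lambda$ is connected, so $W(z)=W(w)$.

For three arcs that meet only at their common origin, the same expression equals $\pi$ or $-\pi$ according to their cyclic order. This is seen by isotoping them to three straight segments. If the chains are fine enough, $\alpha_i(z)$ lies in the union of $S_i'$ and an arbitrarily small disk about $0$. By ($*$) we can replace it, without changing the $\theta_{ij}$, by an arc that runs from $0$ to $f(y_i)$ through the $i$-th end. Thus $W(z)$ gives the cyclic order of the three ends. In the same way $W(w)$ gives the cyclic order of their images.
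\end{proof}

\begin{lem}\label{l.holes}
There is a bijection $H\mapsto H'$ between the holes of $\N$ and the holes of $\Phi(\N)$ such that $\Phi(\partial H)=\partial H'$.
\end{lem}

\begin{proof}
The boundary of $\N$ is a disjoint union of circles and finitely many proper lines. Since $\N\cup\{0,\infty\}$ is connected, each boundary circle bounds a hole by itself. The same is true for $\Phi(\N)$.

Consider the boundary half-lines that converge to $0$. If there are any, they cut a neighborhood of $0$ into sectors, which alternately contain an end of $\N$ and lie in a hole. The same happens at $\infty$. To walk around a hole, we follow a boundary line to $0$ or $\infty$, cross a sector of the hole, and return along the next half-line. As the hole is simply connected, this visits all of its boundary lines.

The map $\Phi$ preserves orientation, so it respects which half-line is on the left of an end and which is on the right. By Lemma \ref{l.order} it also respects the cyclic order of the ends. It therefore commutes with the procedure just described.
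\end{proof}

\subsection{Filling in the holes}

Give each hole its hyperbolic metric. By Koebe's theorem, this metric is uniformly comparable to the flat metric divided by the distance to the boundary. Let $B\subset H$ be the set of points within distance $\delta/100$ of $\partial H$. It is a union of collars of the boundary curves, so $\Phi(B)\subset H'$, and $\Phi(B)$ contains a collar of $\partial H'$ of uniform width. Every point of $A$ is within distance $\pi$ of $\N$ and of $\Phi(\N)$. Hence $B$ and $\Phi(B)$ are $R$-dense in $H$ and $H'$ for the hyperbolic metrics, with $R$ uniform.

\begin{lem}\label{l.qi}
For every $\ell$ there is a uniform $\ell'$ with the following property. If $a,b\in B$ are at hyperbolic distance at most $\ell$ in $H$, then $\Phi(a),\Phi(b)$ are at hyperbolic distance at most $\ell'$ in $H'$. The same holds with the roles of $H$ and $H'$ exchanged.
\end{lem}

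\begin{proof}
Suppose that the first statement fails for a sequence of data $\Lambda_n$, $z_n$, $w_n$, $\N_n$, $\Phi_n$, $H_n$, $a_n$, $b_n$. If the flat distance from $a_n$ to $\partial H_n$ tends to $0$, the geodesic from $a_n$ to $b_n$ eventually lies in $B_n$. Its image has bounded hyperbolic length because $\Phi_n$ is bi-Lipschitz. So we may assume that this distance is bounded below.

Choose $x_n\in\Lambda_n$ whose image in $X_n$ is within $3\delta$ of $a_n$. Apply elements of $G$ so that $(z_n,w_n,x_n)$ converges to a hyperconvex triple, and normalize $f_n(x_n)=g_n(x_n)=1$. By Lemma \ref{l.compact}, along a subsequence, $\Lambda_n$ converges to a $(\K,\eta)$-hyperconvex continuum and $\varphi_n$ converges to its transition map $\varphi$. We may also assume that $(\N_n,\Phi_n)$ converges on compact sets to a thickening $(\N,\Phi)$ of $\varphi$, and that $a_n\to a$ and $b_n\to b$.

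The geodesics from $a_n$ to $b_n$ have bounded flat length and stay a definite distance away from $\N_n$. So $a$ and $b$ lie in the same hole of $\N$. By Lemma \ref{l.holes} applied to the limit, $\Phi(a)$ and $\Phi(b)$ lie in the same hole of $\Phi(\N)$. A path joining them in this hole stays a definite distance away from $\Phi_n(\N_n)$ for large $n$. This bounds the hyperbolic distance from $\Phi_n(a_n)$ to $\Phi_n(b_n)$, a contradiction. The second statement is proved in the same way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{E}]
By Lemma \ref{l.qi} and the density of $B$ and $\Phi(B)$, the restriction $\Phi|_B$ is a uniform quasi-isometry between the hyperbolic planes $H$ and $H'$. Its boundary map is uniformly quasi-symmetric, and it preserves orientation because $\Phi$ does. Its Douady--Earle extension \cite{DE} is a uniformly quasi-conformal homeomorphism $\Psi_H:H\to H'$ at bounded hyperbolic distance from $\Phi|_B$.

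Define a bijection of $A$ to be $\Phi$ on $\N$ and $\Psi_H$ on each hole $H$. Near $\partial H'$, a bounded hyperbolic distance is a small flat distance. So this bijection is continuous, and hence a homeomorphism. It is uniformly quasi-conformal away from the locally finite polygonal set $\partial\N$. That set is removable, and so are the punctures $0$ and $\infty$.
\end{proof}

\section{Kleinian models, proof of Theorem \ref{A}}

We use three classical results.

\begin{thm}[Markovic \cite{Mar}, Hinkkanen \cite{Hin}]\label{t.markovic}
A group of $K$-quasi-symmetric homeomorphisms of the circle is conjugate to a group of M\"obius maps by a $K'$-quasi-symmetric map, where $K'$ depends only on $K$.
\end{thm}

\begin{thm}[Sullivan \cite{Sul}, Tukia \cite{Tuk}]\label{t.sullivan}
A group of $K$-quasi-conformal homeomorphisms of $\CP$ is conjugate to a group of M\"obius maps by a $K'$-quasi-conformal map, where $K'$ depends only on $K$.
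\end{thm}

\begin{lem}[Gluing lemma of Bers and Rickman \cite{Ric}]\label{l.glue}
Let $Z\subset\CP$ be closed. Suppose that a homeomorphism $\psi$ of $\CP$ is $K$-quasi-conformal off $Z$ and agrees on $Z$ with a quasi-conformal homeomorphism $\psi_0$ of $\CP$. Then $\psi$ is quasi-conformal, and $D\psi=D\psi_0$ almost everywhere on $Z$.
\end{lem}

Let $Z\subset\CP$ be a continuum. Its complementary components, the \emph{gaps}, are disks, and each has a circle of prime ends. We will use Lemma \ref{l.glue} as follows. Start with a quasi-conformal homeomorphism $\psi_0$ of $\CP$. On each gap, replace it by a $K$-quasi-conformal map with the same image and the same values on prime ends. The new map is at bounded hyperbolic distance from the old one on every gap. By Koebe's theorem it is therefore continuous along $Z$, and the lemma applies.

\begin{lem}\label{l.prime}
An orientation preserving homeomorphism $\psi$ of $\CP$ that fixes $Z$ pointwise preserves every gap and fixes every prime end.
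\end{lem}

\begin{proof}
Recall that accessible prime ends are dense, and that their landing points are not constant on any interval.

Suppose that $\psi(D)\neq D$ for a gap $D$. Choose a triod in $D$ that lands at three distinct points of $Z$. Its image is a disjoint triod with the same landing points, in the same cyclic order. But the two vertices of a theta graph in the sphere see its edges in opposite cyclic orders. So $\psi(D)=D$.

Suppose that $\psi$ moves a prime end of $D$. Then it moves an accessible one $a$. Choose an accessible prime end $b$ close to $a$ with a different landing point. As $\psi$ preserves the orientation of the circle, the pairs $\{a,\psi(a)\}$ and $\{b,\psi(b)\}$ are linked. Each pair has a single landing point, so crosscuts joining the pairs close up to two Jordan curves. These can be chosen to cross exactly once, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
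Let $Z=\xi^k_z(\Lambda)$, and transport the action of $\Gamma$ to $Z$. For $\gamma\in\Gamma$, the map $\xi^k_z\circ\gamma$ is $\xi^k_{\gamma^{-1}z}$ followed by a M\"obius map. By Theorem \ref{E}, the action of $\gamma$ on $Z$ extends to a uniformly quasi-conformal homeomorphism $\hat\gamma$ of $\CP$. These extensions need not form a group. However, by Lemma \ref{l.prime}, they define an action of $\Gamma$ on the set of gaps and on their prime ends.

Choose one gap $D$ in each orbit. Its stabilizer acts on the circle of prime ends by uniformly quasi-symmetric maps. By Theorem \ref{t.markovic} and the Douady--Earle extension, there is a uniformly quasi-conformal map $\psi_D$ from the unit disk onto $D$ in which this action is M\"obius. For each other gap $D'$ in the orbit, choose $\gamma$ with $D'=\gamma D$ and set $\psi_{D'}=\hat\gamma\circ\psi_D$. Then, for every gap $D'$ and every $\gamma$, the boundary values of $\psi_{\gamma D'}^{-1}\circ\hat\gamma\circ\psi_{D'}$ are those of a M\"obius map $M_{\gamma,D'}$ of the disk.

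Define $\gamma^\sharp$ to be $\gamma$ on $Z$ and $\psi_{\gamma D'}\circ M_{\gamma,D'}\circ\psi_{D'}^{-1}$ on each gap $D'$. Since $M_{\gamma,D'}$ is determined by the action on prime ends, $\gamma\mapsto\gamma^\sharp$ is a group action. The maps $\gamma^\sharp$ and $\hat\gamma$ agree on $Z$ and on prime ends. So $\gamma^\sharp$ is a uniformly quasi-conformal homeomorphism, by Lemma \ref{l.glue}. Theorem \ref{t.sullivan} gives a uniformly quasi-conformal $h$ such that every $\sigma(\gamma)=h\gamma^\sharp h^{-1}$ is M\"obius.

An element of $G$ is determined, continuously, by its effect on one hyperconvex triple. Hence $\sigma$ is faithful, and $\sigma(\Gamma)$ is discrete because $\Gamma$ is. It acts minimally on the continuum $h(Z)$. It is therefore non-elementary, with limit set $h(Z)$.
\end{proof}

By Theorem \ref{E}, a model for one center $z$ is also a model for every other center, with a uniform constant.

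\section{Rigidity and convergence, proofs of Theorems \ref{B} and \ref{D}}

\subsection{Spherical limit sets}

\begin{prop}\label{p.sphere}
Let $\Lambda$ be a uniformly hyperconvex continuum. If some $\xi^k_z$ is surjective, then $\Lambda$ is a Veronese curve, up to the action of $G$.
\end{prop}

\begin{proof}
The set $\Lambda$ is a $2$-sphere, so every tangent projection is a homeomorphism onto $\CP$. Work in a chart at $z$. Fix $k\le d-2$, use $\zeta=p_k$ as a coordinate on $\Lambda-\{z\}$, and regard $p=p_{k+1}$ and $m=(u_x)_{k,k+2}$ as functions of $\zeta$. By (H2), $p$ is a quasi-symmetric homeomorphism of $\C$. So it is absolutely continuous on almost every line, with derivative in $L^2_{\rm loc}$.

The $(k,k+2)$ entry of \eqref{e.entries} reads
\[
|m(\zeta')-m(\zeta)-\zeta\,(p(\zeta')-p(\zeta))|\le C|\zeta'-\zeta|\,|p(\zeta')-p(\zeta)|.
\]
Hence $m$ is absolutely continuous on the same lines, and $dm=\zeta\,dp$. Differentiating in the sense of distributions gives $d\zeta\wedge dp=0$, that is, $\bar\partial p=0$. So $p$ is a holomorphic homeomorphism of $\C$, and is affine.

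After a change of chart, all the $p_k$ are equal to $\zeta$ and $u=1$ at $\zeta=0$. Now \eqref{e.entries} gives $u(\zeta)^{-1}u(\zeta')=1+(\zeta'-\zeta)N+O(|\zeta'-\zeta|^2)$. Therefore $u(\zeta)=\exp(\zeta N)$.
\end{proof}

\subsection{Finitely generated groups}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\sigma$ be a Kleinian model. A finitely generated Kleinian group is finitely presented \cite{Sco}, and its limit set is locally connected if it is connected \cite{Mj17}. This gives (1).

The limit set of $\sigma$ is $\CP$ or has zero area \cite{Ago,CG,Can93}. In the first case we apply Proposition \ref{p.sphere}; the stabilizer of the Veronese curve is $\iota(\PSL(2,\C))$. In the second case, quasi-conformal maps preserve null sets, and the statement about gaps is Ahlfors' Finiteness Theorem \cite{Ahl}. This gives (2).

If $\Gamma$ is not geometrically finite, neither is $\sigma(\Gamma)$, and its limit set has Hausdorff dimension $2$ \cite{BJ}. Quasi-conformal maps preserve this property \cite{GV}, so $\xi^k_z(\Lambda)$ has dimension $2$. As $\xi^k_z$ is locally Lipschitz on $\Lambda-\{z\}$, the dimension of $\Lambda$ is at least $2$.

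For the upper bound, fix a compact subset of $\Lambda-\{z\}$. On it, by \eqref{e.entries}, a Riemannian distance is comparable to $d_*=\max_kd_k$. Let $E$ be a subset that is $r$-separated for $d_*$. By connectedness, for each $x\in E$ there are $y$ and $k=k(x)$ with $d_*(x,y)=d_k(x,y)=r$. If $x'\in E-\{x\}$, then $d_l(x,x')\ge r\ge d_l(x,y)$ for some $l$. So (H2) gives $d_k(x,x')\ge r/\eta(1)$. The points with a given value of $k(x)$ thus project to an $r/\eta(1)$-separated subset of a bounded planar region. Hence $|E|=O(r^{-2})$, which proves (3).
\end{proof}

\subsection{Convergence}

\begin{proof}[Proof of Theorem \ref{D}]
Let $e_n=h_n\circ\xi^k_{z_n}:\Lambda_n\to\CP$ be the conjugacies of Theorem \ref{A}; passing to a subsequence, we may assume that $k$ is fixed. The limit $\sigma$ is discrete, faithful and non-elementary, by J\o rgensen's theorem. Choose three elements that are loxodromic for $\sigma$, with distinct attracting points. Their attracting points for $\sigma_n$ form triples that converge to a triple of distinct points. Let $\tau_n\subset\Lambda_n$ be the preimages of these triples under $e_n$.

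By (H1) we may conjugate $\rho_n$ so that, along a subsequence, $\tau_n$ converges to a hyperconvex triple. We may also assume $\Lambda_n\to\Lambda$ and $z_n\to z$. Apply Lemma \ref{l.compact} and the compactness of normalized $K$-quasi-conformal maps. Along a further subsequence there is an embedding $e=h\circ\xi^k_z$ of $\Lambda$, with $h$ quasi-conformal, such that $e_n(x_n)\to e(x)$ whenever $x_n\to x$.

For $\gamma\in\Gamma$, the triples $e_n(\rho_n(\gamma)\tau_n)=\sigma_n(\gamma)e_n(\tau_n)$ converge to a triple of distinct points. So $\rho_n(\gamma)\tau_n$ converges to a triple of distinct points of $\Lambda$, which is hyperconvex. Hence $\rho_n(\gamma)$ converges to some $\rho(\gamma)\in G$. The representation $\rho$ preserves $\Lambda$, and $e\circ\rho(\gamma)=\sigma(\gamma)\circ e$. It is discrete and faithful because $\sigma$ is.

The closed invariant set $e(\Lambda)$ contains the limit set of $\sigma$. If this is $\CP$, then $\Lambda$ is a Veronese curve by Proposition \ref{p.sphere}. So, up to conjugation, $\rho=\iota\circ\sigma'$, and $h$ conjugates $\sigma'$ to $\sigma$. By Sullivan's rigidity theorem \cite{Sul}, a finitely generated Kleinian group with limit set $\CP$ has no nontrivial quasi-conformal deformations. So $h$ is M\"obius.
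\end{proof}

The same argument shows that a uniformly hyperconvex group can differ from a Kleinian one only near the boundary of the convex core of its model. This is a higher rank form of McMullen's inflexibility \cite{McM}.

\begin{cor}
For every neighborhood $\mathcal U\subset\mathcal S$ of the Veronese shape there is a uniform $R$ with the following property. Let $e=h\circ\xi^k_z$ be a conjugacy given by Theorem \ref{A}, and let $\tau$ be a triple in $\Lambda$. If the convex hull of $e(\Lambda)$ in $\mathbb H^3$ contains the ball of radius $R$ about the center of the ideal triangle $e(\tau)$, then the shape of $\tau$ lies in $\mathcal U$.
\end{cor}

\begin{proof}
Take counterexamples with $R\to\infty$, normalized so that $e_n(\tau_n)=(0,1,\infty)$ and $\tau_n$ converges. As above we obtain a limit $e:\Lambda\to\CP$. The convex hull of $e(\Lambda)$ is all of $\mathbb H^3$, so $e$ is surjective. By Proposition \ref{p.sphere}, the shapes of $\tau_n$ converge to $\exp N$, a contradiction.
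\end{proof}

\section{Surface groups, proof of Theorem \ref{C}}\label{s.surface}

Let $\Gamma=\pi_1(S)$ and let $\rho$ be as in Theorem \ref{C}. For each $k$ let $\sigma_k$ be a Kleinian model for the $k$-th projection. It is a Kleinian surface group without parabolics. By Bonahon \cite{Bon} it is quasi-Fuchsian, singly degenerate or doubly degenerate.

By Mj \cite{Mj14a,Mj14b}, there is a continuous equivariant surjection from $\partial\Gamma$ onto the limit set of $\sigma_k$. It identifies two points exactly when they are the endpoints of a leaf, or ideal vertices of a complementary polygon, of an ending lamination. This is what we mean by \emph{collapsing} a lamination. We obtain a continuous equivariant surjection
\[
\xi:\partial\Gamma\to\Lambda.
\]
It is unique, since it sends attracting fixed points to attracting fixed points. In particular the three cases, and the laminations, do not depend on $k$.

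\subsection{Eigenvalue gaps}

Let $\gamma\ne1$ have attracting and repelling points $z,w\in\Lambda$. In a chart at $z$ with origin $w$, the element $\rho(\gamma)$ is diagonal. It multiplies $p_k$ by the ratio $L^k_\rho(\gamma)$ of its $k$-th and $(k+1)$-th diagonal entries. As $z$ is attracting, $|L^k_\rho(\gamma)|>1$. So $\rho(\gamma)$ has eigenvalues of distinct moduli, and $z$ is its attracting flag.

A uniformly quasi-conformal map of $\CP$ conjugates this multiplication, on $\xi^k_z(\Lambda)$, to $\sigma_k(\gamma)$. Such maps and their inverses are H\"older with a uniform exponent. Hence there is a uniform $K$ with
\begin{equation}\label{e.lengths}
K^{-1}\ell_{\sigma_k}(\gamma)\le\log|L^k_\rho(\gamma)|\le K\ell_{\sigma_k}(\gamma),
\end{equation}
where $\ell_{\sigma_k}$ is the translation length in $\mathbb H^3$.

\begin{lem}\label{l.irr}
Every finite index subgroup of $\Gamma$ acts irreducibly on $\C^d$.
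\end{lem}

\begin{proof}
Let $V$ be an invariant subspace. If $(z,w)$ is the pair of fixed points of an element of the subgroup, then $V$ is a sum of lines $z^i\cap w^{d-i+1}$. Such pairs are dense in $\Lambda\times\Lambda$, so this holds for all pairs of distinct points.

Work in a chart at $z$ with origin $w$, and let $x$ be a third point. Both $V$ and $u_x^{-1}V$ are coordinate subspaces, and they have the same position relative to the flag $z$. So they are equal. Since all $p_k(u_x)$ are nonzero, $u_x$ is a regular unipotent element, and its only invariant subspaces are the $z^j$. Thus $V=z^j$, and likewise $V=w^j$. By transversality $j$ is $0$ or $d$.
\end{proof}

\subsection{Ahlfors--Bers parameters}

Suppose that the models are singly degenerate, and fix $t_0\in\partial\Gamma$. The continuum $\xi^k_{\xi(t_0)}(\Lambda)$ has exactly one gap. The action of $\Gamma$ on its prime ends is quasi-symmetrically conjugate to a cocompact Fuchsian action. So the circle of prime ends is canonically identified with $\partial\Gamma$.

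\begin{dfn}[Ahlfors--Bers parameter]
The parameter $E^k_\rho$ is the homeomorphism from $\partial\Gamma$ to the unit circle given by this identification and a Riemann map of the gap. It is taken up to conformal automorphisms of the disk.
\end{dfn}

For an Anosov representation there are two gaps, and the same construction gives the leaves over $t_0$ of the two laminated parameters of \cite{FPV2}.

\begin{proof}[Proof of Theorem \ref{C}]
Suppose that the models are quasi-Fuchsian. Then $\xi$ is a homeomorphism and $\ell_{\sigma_k}$ is comparable to the stable word length. By \eqref{e.lengths} and the eigenvalue characterization of Kassel--Potrie \cite{KP}, $\rho$ is $k$-Anosov for every $k$. Its boundary map agrees with $\xi$ on attracting fixed points, and hence everywhere. So $\rho$ is fully hyperconvex.

Suppose that the models are doubly degenerate. Then the tangent projections are surjective. By Proposition \ref{p.sphere}, $\rho$ is conjugate to $\iota\circ\sigma$, where $\sigma$ is itself a Kleinian model. This is (3).

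Finally, let $\rho$ and $\rho'$ have singly degenerate models, the same lamination $\lambda$, and the same parameters $E^k$. The maps $\xi$ and $\xi'$ have the same fibers, so they induce an equivariant homeomorphism $J:\Lambda\to\Lambda'$.

Fix $k$. The equality $E^k_\rho=E^k_{\rho'}$ implies that the two gaps induce the same orientation on $\partial\Gamma$. So $\sigma_k$ and $\sigma_k'$ have the ending lamination $\lambda$ on the same side. By the Ending Lamination Theorem \cite{BCM} and the Ahlfors--Bers parametrization, they are quasi-conformally conjugate. Hence, for $z=\xi(t_0)$, the map
\[
\xi^k_{J(z)}\circ J\circ(\xi^k_z)^{-1}
\]
extends to a quasi-conformal homeomorphism of $\CP$ that is equivariant on prime ends. Since $E^k_\rho=E^k_{\rho'}$, its values on prime ends are those of a conformal map between the gaps. Replace it on the gap by that conformal map. By Lemma \ref{l.glue} the result is quasi-conformal. It is conformal almost everywhere, by Theorem \ref{B}(2), and is therefore M\"obius.

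By equivariance, the displayed map is M\"obius for every $z$ in the orbit of $\xi(t_0)$. By minimality and Lemma \ref{l.compact}, it is M\"obius for every $z\in\Lambda$. Taking $z$ to be the attracting point of $\gamma$, we get $L^k_\rho(\gamma)=L^k_{\rho'}(\gamma)$ for all $\gamma$ and all $k$.

It is shown in \cite[\S7.2]{FPV2} that two representations of $\pi_1(S)$, whose nontrivial elements have eigenvalues of distinct moduli, are conjugate if they have the same eigenvalue ratios. That argument compares traces on a finite index subgroup, and it applies here by Lemma \ref{l.irr}. So $\rho$ and $\rho'$ are conjugate.
\end{proof}

\end{document}
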